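\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

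\title[Sharp hyper-viscosity thresholds]{Sharp hyper-viscosity thresholds and non-uniqueness for the primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The periodic $3$-D primitive equations are studied with full, horizontal or vertical hyper-viscosity of order $l\geq1$. It is shown that Leray-Hopf weak solutions are unique for all initial data in $L^2$ if and only if $l\geq 5/4$ in the first case, if and only if $l\geq 4/3$ in the second, and for no $l$ in the third. The sufficient values known before were $8/5$ and $2$. Below the thresholds, a continuum of solutions with the same initial value is constructed without any external force. This includes the classical viscous primitive equations, so the uniqueness problem for the weak solutions of Lions, Temam and Wang has a negative answer in three dimensions. For the Navier-Stokes equations, horizontal hyper-viscosity with $l\geq4/3$ is shown to be sufficient as well.
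\end{abstract}

\maketitle

\section{Introduction}

This article is about the uniqueness of finite energy solutions to the $3$-D primitive equations and the $3$-D Navier-Stokes equations, and about the amount of dissipation that guarantees it. The primitive equations are the hydrostatic model of ocean and atmosphere dynamics. Their vertical velocity has no evolution equation. It is recovered from the horizontal velocity $v$ by
\[
w(v)=-\int_{-\pi}^z\div_H v ,
\]
which costs one horizontal derivative and is non-local in $z$.

Numerical models often add a term $\varepsilon(-\Delta)^l$ or $\varepsilon(-\Delta_H)^l$ to the viscosity, where $\Delta_H=\partial_x^2+\partial_y^2$. For the Navier-Stokes equations, Lions \cite{Lions} proved that $(-\Delta)^{5/4}$ makes weak solutions unique. Hussein \cite{Hussein} obtained uniqueness for the primitive equations with $(-\Delta)^{8/5}$, and for both systems with $(-\Delta_H)^2$. He left the optimality of these exponents open, as well as the effect of purely vertical hyper-viscosity.

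The purpose here is to determine the optimal exponents for the primitive equations. Suppose that the dissipation has order $2\alpha$ horizontally and $2\beta$ vertically. A field of unit energy with horizontal frequency $N$ and vertical frequency $M$ can have amplitude $NM^{1/2}$. Its advection rate $N^2M^{1/2}$ is dominated by the dissipation rate $N^{2\alpha}+M^{2\beta}$ for all $N,M\geq1$ exactly if
\begin{equation}\label{eq:threshold}
\frac1\alpha+\frac1{4\beta}\leq1 .
\end{equation}
First, \eqref{eq:threshold} is shown to imply uniqueness for both systems, including the case of equality. This lowers $8/5$ to $5/4$ and $2$ to $4/3$. Second, whenever \eqref{eq:threshold} fails, the unforced primitive equations are shown to have infinitely many Leray-Hopf solutions for some initial value. The second result covers the ordinary viscosity $-\Delta$.

For uniqueness, the difference of two solutions is measured in $H^{-1/2}_zL^2_{xy}$, and a logarithmic loss is absorbed as in Yudovich's theorem. This device is due to Iftimie \cite{Iftimie} and Paicu \cite{Paicu} for the Navier-Stokes equations without vertical viscosity. Li, Liu, Titi and Wang \cite{LLTW} recently used it to prove uniqueness for the $2$-D viscous primitive equations. Here it is combined with a trilinear estimate adapted to \eqref{eq:threshold}.

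For non-uniqueness, the initial value is a sum of horizontally concentrated waves which oscillate rapidly in $z$ and fill the whole depth. Their mean stress is almost independent of $z$, so its gradient part is absorbed by the surface pressure, and the linear heat flow is an approximate solution. A perturbation with low vertical frequency displaces the waves through $w$, and the resulting change of stress acts back on the perturbation. This resembles the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. As $t\to0$, the feedback is described by a discretely self-similar Volterra equation. For certain \emph{complex} wave profiles this equation has a positive kernel and is easily seen to be unstable. Subharmonicity of the spectral radius and the Phragm\'en-Lindel\"of principle then yield unstable \emph{real} profiles. Bounding growth rates from below by complexification and subharmonicity is an idea of Herman \cite{Herman}.

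Weak solutions of the viscous primitive equations were constructed by Lions, Temam and Wang \cite{LTW}, and global strong solutions for data in $H^1$ by Cao and Titi \cite{CaoTiti}. Uniqueness of weak solutions is known under extra assumptions, see \cite{LiTiti,BinzIida} and the references there. Boutros, Markfelder and Titi \cite{BMT} proved non-uniqueness by convex integration for generalized solutions outside the Leray-Hopf class. In that class the $3$-D problem had remained open, cf.\ \cite{LLTW}.

Deriving non-uniqueness from an instability in similarity variables goes back to Jia and \v Sver\'ak \cite{JS} and Vishik \cite{Vishik}. For the forced Navier-Stokes equations this was carried out by Albritton, Bru\'e and Colombo \cite{ABC}, and for all $l<5/4$ by Khor, Miao and Su \cite{KMS}. For the unforced Navier-Stokes equations on $\R^3$ with $l=1$, there are a computer-assisted proof by Hou, Wang and Yang \cite{HWY} and an analytic one by Hou, Qin, Song and Zhang \cite{HQSZ}. The latter work and that of Coiculescu and Palasek \cite{CP} also start from lacunary data and pass a discrepancy from small scales to large ones. Their mechanisms differ from the hydrostatic one used here, and none of these results is needed below.

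Section~\ref{sec:pre} fixes the setting. The theorems are stated in Section~\ref{sec:main} and proven in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

Let $\Omega=(-\pi,\pi)^3$, with all functions periodic. Other side lengths, such as those in \cite{Hussein}, only change constants. Write $u=(v,w)$ with $v=(v_1,v_2)$, and let $\bar v$ be the vertical mean of $v$. The hyper-viscous Navier-Stokes equations are
\begin{equation}\label{eq:NS}
\partial_tu+u\cdot\nabla u+Au+\nabla p=f,\qquad \div u=0,\qquad u(0)=u_0,\tag{HNS}
\end{equation}
and the hyper-viscous primitive equations are
\begin{equation}\label{eq:PE}
\begin{gathered}
\partial_tv+v\cdot\nabla_Hv+w(v)\partial_zv+Av+\nabla_Hp=f,\qquad \partial_zp=0,\\
\div_H\bar v=0,\qquad v\text{ even in }z,\qquad v(0)=v_0 .
\end{gathered}\tag{HPE}
\end{equation}
The parity condition encodes impermeable, stress-free walls at $z=-\pi$ and $z=0$. For $l\geq1$ and $\varepsilon>0$, the operator $A$ and its orders $(\alpha,\beta)$ are one of
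\[
\begin{array}{llll}
(i)& A=-\nu\Delta+\varepsilon(-\Delta)^l, &\nu\geq0, &(\alpha,\beta)=(l,l),\\
(ii)& A=-\nu\Delta+\varepsilon(-\Delta_H)^l, &\nu>0, &(\alpha,\beta)=(l,1),\\
(iii)& A=-\nu\Delta+\varepsilon(-\partial_z^2)^l, &\nu>0, &(\alpha,\beta)=(1,l).
\end{array}
\]

\subsection{Function spaces}
Wave vectors are written $k=(\xi,m)\in\Z^2\times\Z$, and $\jb{\cdot}=\max\{1,|\cdot|\}$. The $L^2$-norm is normalized by $\norm{\psi}^2=\sum_k|\hat\psi(k)|^2$. Let $L^2_\sigma$ be the space of divergence free fields in $L^2(\Omega)^3$, and $L^2_{\bar\sigma}$ the space of $v\in L^2(\Omega)^2$ which are even in $z$ and satisfy $\div_H\bar v=0$.

To treat both systems together, let $\cH=L^2_\sigma$, $\psi=u$ and $u(\psi)=u$ for \eqref{eq:NS}, and let $\cH=L^2_{\bar\sigma}$, $\psi=v$ and $u(\psi)=(v,w(v))$ for \eqref{eq:PE}. The orthogonal projection $\PP$ onto $\cH$ is a Fourier multiplier. For \eqref{eq:PE} it changes only the modes with $m=0$ of an even field. Both systems read
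\begin{equation}\label{eq:abstract}
\partial_t\psi+A\psi+\cF(\psi,\psi)=f,\qquad \cF(\psi,\psi')=\PP\big(u(\psi)\cdot\nabla\psi'\big)=\PP\div\big(u(\psi)\otimes\psi'\big).
\end{equation}
By incompressibility, the vertical component $w$ of $u(\psi)$ satisfies
\begin{equation}\label{eq:w}
|\hat w(k)|\leq\frac{\jb\xi}{\jb m}|\hat\psi(k)| .
\end{equation}
For \eqref{eq:PE} one has more precisely $\hat w(k)=-\xi\cdot\hat v(k)/m$ if $m\neq0$, and $\hat w(\xi,0)=0$.

\subsection{Symbols and operator domains}
The symbol $a$ of $A$ satisfies
\begin{equation}\label{eq:symbol}
c(|\xi|^{2\alpha}+|m|^{2\beta})\leq a(\xi,m)\leq C(1+|\xi|^{2\alpha}+|m|^{2\beta}),\qquad |m\,\partial_ma|\leq 2l\,a .
\end{equation}
Moreover, the limit
\begin{equation}\label{eq:ainfty}
a_\infty(\xi,m)=\lim_{\tau\to0}\tau\, a\big(\tau^{-1/(2\alpha)}\xi,\tau^{-1/(2\beta)}m\big)
\end{equation}
exists locally uniformly on $\R^3$. It equals $c_1(|\xi|^2+m^2)^l$ in case $(i)$ and $c_1|\xi|^{2\alpha}+c_2|m|^{2\beta}$ otherwise, with $c_1,c_2>0$. In particular, it is strictly increasing in $|\xi|$. Set $\cV=D(A^{1/2})\subset\cH$, with dual $\cV'$ and norm
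\[
\norm\psi_\cV=\norm{\lambda\hat\psi}_{\ell^2},\qquad \lambda(k)=\jb\xi^\alpha+\jb m^\beta .
\]

\subsection{Weak solutions}
\begin{definition}
Let $T\in(0,\infty)$, $\psi_0\in\cH$ and $f\in L^2(0,T;\cV')$. A \emph{weak solution} is a function $\psi\in C^w([0,T];\cH)\cap L^2(0,T;\cV)$ with $\psi(0)=\psi_0$ which satisfies \eqref{eq:abstract} in the sense of distributions. It is a \emph{Leray-Hopf solution} if
\begin{equation}\label{eq:energy}
\norm{\psi(t)}^2+2\int_s^t\norm{A^{1/2}\psi}^2\leq\norm{\psi(s)}^2+2\int_s^t\jb{f,\psi}
\end{equation}
holds for $s=0$ and almost all $s>0$, and for all $t\in[s,T]$. The \emph{energy equality} means equality in \eqref{eq:energy} for all $s\le t$.
\end{definition}

The solutions considered in \cite{Hussein} are weak solutions in this sense. Since $u(\psi)\otimes\psi\in L^2(0,T;L^1)$, each Fourier coefficient of a weak solution is absolutely continuous in time. Leray-Hopf solutions exist for all data by the usual Galerkin method, cf.\ \cite{Lions,LTW}.

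\section{Main results}\label{sec:main}

Condition \eqref{eq:threshold} means $l\geq5/4$ in case $(i)$ and $l\geq4/3$ in case $(ii)$. It never holds in case $(iii)$. Case $(i)$ of the first theorem is the result of Lions.

\begin{theorem}[Hyper-viscous Navier-Stokes equations]\label{thm:NS}
Let $A$ be as in $(i)$ with $l\geq5/4$ or as in $(ii)$ with $l\geq4/3$. For every $u_0\in L^2_\sigma$ and $f\in L^2(0,T;\cV')$ there is exactly one weak solution of \eqref{eq:NS}. It satisfies the energy equality and belongs to $C([0,T];L^2_\sigma)\cap L^2(0,T;\cV)$. In this space it depends continuously on $(u_0,f)$.
\end{theorem}

\begin{theorem}[Hyper-viscous primitive equations]\label{thm:PE}\leavevmode
\begin{itemize}
\item[(a)] Let $A$ be as in $(i)$ with $l\geq5/4$ or as in $(ii)$ with $l\geq4/3$. For every $v_0\in L^2_{\bar\sigma}$ and $f\in L^2(0,T;\cV')$ there is exactly one weak solution of \eqref{eq:PE}. It satisfies the energy equality and belongs to $C([0,T];L^2_{\bar\sigma})\cap L^2(0,T;\cV)$. In this space it depends continuously on $(v_0,f)$.
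\item[(b)] Let $A$ be as in $(i)$ with $1\leq l<5/4$, as in $(ii)$ with $1\leq l<4/3$, or as in $(iii)$ with any $l\geq1$, that is,
\[
\sigma_0:=\frac1\alpha+\frac1{4\beta}-1>0 .
\]
Then there are $v_0\in L^2_{\bar\sigma}$, $T_0>0$ and global Leray-Hopf solutions $v^\rho$, $\rho\in[-1,1]$, of \eqref{eq:PE} with $f=0$ and $v^\rho(0)=v_0$, which are pairwise different on $(0,T_0)$. On $[0,T_0]$ they are continuous in $L^2$ and satisfy the energy equality, and $v^\rho(t)\in D(A)$ for $0<t\leq T_0$. The initial value lies in $D(A^s)$ for all $s<\sigma_0$, and it can be chosen arbitrarily small in any one of these spaces.
\end{itemize}
\end{theorem}

\begin{remarks}\leavevmode
\begin{itemize}
\item[(a)] For $A=-\Delta$, part (b) gives non-uniqueness for arbitrarily small data in $H^s$, for any $s<1/2$. By \cite{CaoTiti}, each $v^\rho$ continues as a strong solution for all $t>0$.
\item[(b)] The uniqueness statements do not assume the energy inequality.
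\item[(c)] For its larger exponents, \cite{Hussein} also gives $\partial_t\psi\in L^2(0,T;\cV')$. This is neither claimed nor used here.
\end{itemize}
\end{remarks}

Theorem~\ref{thm:PE} decides every case for the primitive equations. For the Navier-Stokes equations only sufficiency is proven. Their exponent $5/4$ is optimal for the forced problem on $\R^3$ by \cite{KMS}. Whether $4/3$ is optimal for them is not settled here, since the construction below relies on the hydrostatic pressure.

\section{Proofs}\label{sec:proofs}

Throughout, $k=(\xi,m)$, $k'=(\xi',m')$ and $k''=(\xi'',m'')$ are related by $k=k'+k''$, and sums without a range run over all such triples. In Subsections~\ref{ss:est} and~\ref{ss:unique} condition \eqref{eq:threshold} is assumed, so that $\alpha>1$.

\subsection{Some estimates}\label{ss:est}
For sequences on $\Z^3$ write $\norm g=\norm g_{\ell^2}$ and $\norm g_\cV=\norm{\lambda g}$.

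\begin{lemma}\label{lem:tri}
Let $g_1,g_2,g_3\geq0$, $J\geq2$ and $\tilde g_1=\big(\sqrt{\log J}+J^{-1/2}\jb m^{1/2}\big)g_1$. Then
\begin{align}
\sum\jb\xi\, g_1(k)g_2(k')g_3(k'')&\leq C\big(\norm{g_1}_\cV\norm{g_2}+\norm{g_1}\norm{g_2}_\cV\big)\norm{g_3}_\cV,\label{eq:tri0}\\
\sum\jb\xi\frac{\jb{m''}^{1/2}}{\jb m^{1/2}}\, g_1(k)g_2(k')g_3(k'')&\leq C\big(\norm{\tilde g_1}_\cV\norm{g_2}+\norm{\tilde g_1}\norm{g_2}_\cV\big)\norm{g_3}_\cV .\label{eq:tri1}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that each $g_i$ is supported where $\lambda_i\leq\lambda<2\lambda_i$, with $\lambda_i$ dyadic. Let $\lambda_-$ and $\lambda_+$ be the smallest and the largest of the $\lambda_i$. The sums vanish unless the two largest $\lambda_i$ are comparable. Put $G_i(m)=\norm{g_i(\cdot,m)}_{\ell^2(\Z^2)}$. The lowest block contains at most $C\lambda_-^{2/\alpha}$ horizontal frequencies, so Young's inequality gives for fixed $m,m'$
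\[
\sum_{\xi=\xi'+\xi''}\jb\xi\, g_1(k)g_2(k')g_3(k'')\leq C(\lambda_+\lambda_-)^{1/\alpha}G_1(m)G_2(m')G_3(m'').
\]
Now apply Young's inequality in the vertical frequencies. For \eqref{eq:tri0} use $\norm{G_3}_{\ell^1}\leq C\lambda_3^{1/(2\beta)}\norm{g_3}$. For \eqref{eq:tri1} use $\jb{m''}^{1/2}\leq C\lambda_3^{1/(2\beta)}$ and $\sum_m\jb m^{-1/2}G_1(m)\leq C\norm{\tilde g_1}$. The last bound follows from the Cauchy-Schwarz inequality, applied separately to $|m|\leq J$ and $|m|>J$.

Since $1/(2\beta)\leq2-2/\alpha$ by \eqref{eq:threshold}, the two sums are at most $\norm{g_1}\norm{g_2}\norm{g_3}$ and $\norm{\tilde g_1}\norm{g_2}\norm{g_3}$, respectively, times
\[
C(\lambda_+\lambda_-)^{1/\alpha}\lambda_3^{2-2/\alpha}\leq C\lambda_+\lambda_3\cdot
\begin{cases}(\lambda_-/\lambda_+)^{1-1/\alpha}&\text{if }\lambda_3=\lambda_-,\\ (\lambda_-/\lambda_+)^{1/\alpha}&\text{otherwise.}\end{cases}
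\]
Both exponents are positive. For general $g_i$, decompose dyadically, sum the geometric series in $\lambda_-$, and apply the Cauchy-Schwarz inequality to the two comparable blocks.
\end{proof}

\subsection{Energy equality and uniqueness}\label{ss:unique}
\begin{proof}[Proof of Theorems~\ref{thm:NS} and~\ref{thm:PE} (a)]
Let $\mu\colon\Z\to(0,1]$ be even with $m\mu(m)$ bounded, and regard it as a Fourier multiplier. For $\psi_i\in L^\infty(0,T;\cH)\cap L^2(0,T;\cV)$ one has
\begin{equation}\label{eq:form}
\jb{\cF(\psi_3,\psi_2),\mu\psi_1}=\sum i\mu(m)\,\big(k\cdot\widehat{u(\psi_3)}(k'')\big)\,\hat\psi_2(k')\cdot\overline{\hat\psi_1(k)} .
\end{equation}
By \eqref{eq:w}, the terms are bounded by $C_\mu(\jb\xi+\jb{\xi'})|\hat\psi_1(k)||\hat\psi_2(k')||\hat\psi_3(k'')|$. By \eqref{eq:tri0} and the symmetry $k\leftrightarrow k'$, the sum of these bounds is integrable in time. Hence the equations for the Fourier coefficients of a weak solution, or of a difference of two, may be multiplied by $\mu(m)\overline{\hat\psi_1(k)}$ and summed. If $\psi_1=\psi_2$, adding the complex conjugate and exchanging $k$ and $k'$ gives
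\begin{equation}\label{eq:sym}
2\jb{\cF(\psi_3,\psi_1),\mu\psi_1}=\sum i\big(\mu(m)k-\mu(m')k'\big)\cdot\widehat{u(\psi_3)}(k'')\;\hat\psi_1(k')\cdot\overline{\hat\psi_1(k)} .
\end{equation}

\emph{Energy equality.} Let $\psi$ be a weak solution and $\mu(m)=\min\{1,J/\jb m\}$. Then $|m\mu(m)-m'\mu(m')|\leq|m''|$. So by \eqref{eq:w}, for $\psi_1=\psi_3=\psi$ the terms in \eqref{eq:sym} have the integrable majorant above, with a constant independent of $J$. As $J\to\infty$ each term tends to zero, because $k''\cdot\widehat{u(\psi)}(k'')=0$. Dominated convergence yields the energy equality. Together with weak continuity it gives $\psi\in C([0,T];\cH)$.

\emph{Stability.} Let $\psi,\psi'$ be weak solutions with forces $f,f'$. Then $\delta=\psi-\psi'$ solves
\[
\partial_t\delta+A\delta+\cF(\psi,\delta)+\cF(\delta,\psi')=f-f' .
\]
Take $\mu(m)=1/\jb m$, so that $m\mu(m)=\sgn m$. Both non-linear terms, tested with $\mu\delta$, are bounded by a multiple of
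\[
\Sigma=\sum\frac{\jb\xi}{\jb m}|\hat\delta(k)||\hat\delta(k')|\big(|\hat\psi(k'')|+|\hat\psi'(k'')|\big).
\]
For the horizontal derivatives this is clear from \eqref{eq:form}. For $\partial_z(w(\delta)\psi')$ it follows from \eqref{eq:w} and $k\leftrightarrow k'$. For $\partial_z(w(\psi)\delta)$ use \eqref{eq:sym}. The factor $\sgn m-\sgn m'$ vanishes unless $\jb{m''}\geq\max\{\jb m,\jb{m'}\}$, and then $\jb{\xi''}/\jb{m''}\leq\jb\xi/\jb m+\jb{\xi'}/\jb{m'}$.

Put $\phi=\jb m^{-1/2}|\hat\delta|$. Since $\jb{m'}^{1/2}\leq\jb m^{1/2}+\jb{m''}^{1/2}$, Lemma~\ref{lem:tri} with $g_1=g_2=\phi$ gives
\[
\Sigma\leq C\big(\norm\psi_\cV+\norm{\psi'}_\cV\big)\Big(\sqrt{\log J}\,\norm\phi\norm\phi_\cV+J^{-1/2}\norm\delta\norm\delta_\cV\Big).
\]
The factor $\norm\phi_\cV$ is absorbed by the dissipation. With $y=\norm\phi^2$ and $g=1+\norm\psi_\cV^2+\norm{\psi'}_\cV^2\in L^1(0,T)$, one obtains for all $J\geq2$
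\[
y'\leq Cg\,(y\log J+J^{-1/2})+C\norm{f-f'}_{\cV'}\norm\delta_\cV .
\]
Here and in the rest of this proof, constants depend only on $A$, $T$ and bounds for the data. Divide $[0,T]$ into a bounded number of intervals $[t_j,t_{j+1}]$ on which $C\int g\leq1/4$, and let $\epsilon=\norm{f-f'}_{L^2(0,T;\cV')}$. On each interval, Gr\"onwall's inequality gives
\[
y\leq CJ^{1/4}(y(t_j)+\epsilon)+CJ^{-1/4}.
\]
Optimizing in $J$ yields $y\leq C(y(t_j)+\epsilon)^{1/2}$. Thus $\sup y\leq C(y(0)+\epsilon)^\kappa$ for some $\kappa>0$, which proves uniqueness.

\emph{Continuous dependence.} If the data converge, the last estimate and the energy bounds show that $\psi_n\rightharpoonup\psi$ in $L^2(0,T;\cV)$, and that $\psi_n(t_n)\rightharpoonup\psi(t)$ in $\cH$ whenever $t_n\to t$. By the energy equality and weak lower semicontinuity, both terms on the left of \eqref{eq:energy} with $s=0$ converge. Hence both convergences are strong.
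\end{proof}

\subsection{A concentrating heat flow}\label{ss:heat}
From now on, \eqref{eq:PE} is considered with $f=0$ and $\sigma_0>0$. Note that $\sigma_0\leq1/4$. For $0<t\leq1$ and $n\in\Z$ set
\[
N=t^{-\frac1{2\alpha}},\quad M=t^{-\frac1{2\beta}},\quad q=4^\alpha,\quad\tau_n=q^{-n},\quad N_n=\tau_n^{-\frac1{2\alpha}}=2^n,\quad M_n=\tau_n^{-\frac1{2\beta}},\quad r_n=t/\tau_n .
\]
For each $\epsilon>0$, the sum $\sum_nr_n^\epsilon e^{-cr_n}$ is bounded uniformly in $t$.

The construction has the following parameters, to be fixed in this order: two \emph{profiles} $b_0,b_1\in C_c(\R^2;\C)$, an exponent $\gamma\in(0,\frac1{8\beta})$, integers $m_*$ and $n_*$, and a time $T\leq m_*^{-2\beta}$. The constants $c,C$ do not depend on $m_*,n_*,T$. The symbol $o(1)$ denotes an operator whose norm tends to zero as $T\to0$, the other parameters being fixed. A profile is \emph{hermitian} if $b(-\xi)=\overline{b(\xi)}$.

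The vertical frequencies of level $n$ are
\[
\cC_n=\{\kappa_n,\ \kappa_n+1,\ \kappa_n'-1,\ \kappa_n'\},\qquad\kappa_n=\lfloor M_n\rfloor,\quad\kappa_n'=\kappa_n+\lfloor M_n^{1/2}\rfloor .
\]
To these four numbers assign the profiles $b^\kappa=b_0,\ b_1,\ -b_1,\ b_0$, in this order. Let $n_*$ be so large that for $n\geq n_*$ one has $\cC_n\subset[M_n/2,2M_n]$ and the following separation property:
\begin{itemize}
\item[(S)] If $\kappa\in\cC_n$ and $\tilde\kappa\in\cC_{n'}$, $n_*\leq n'\leq n$, then either $\kappa=\tilde\kappa$, or $\{\kappa,\tilde\kappa\}$ is one of the pairs $\{\kappa_n,\kappa_n+1\}$, $\{\kappa_n'-1,\kappa_n'\}$, or $|\kappa-\tilde\kappa|\geq\frac12M_n^{1/2}>2m_*$.
\end{itemize}
With $e_1=(1,0)^T$ define $h=\sum_{n\geq n_*}h_n$ and $v_0=h(0)$ by
\begin{equation}\label{eq:h}
h_n=e_1\sum_{\kappa\in\cC_n}B_\kappa(t,x,y)\cos\kappa z,\qquad \hat B_\kappa(t,\xi)=\tau_n^{\sigma_0}N_n^{-1}\,b^\kappa(\xi/N_n)\,e^{-ta(\xi,\kappa)} .
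\end{equation}
Thus $h(t)=e^{-tA}v_0$, and $h$ is real if the profiles are hermitian. With $U_n=\tau_n^{\sigma_0}N_n$ one has
\begin{equation}\label{eq:hn}
\norm{\hat h_n(t)}_{\ell^1}\leq CU_ne^{-cr_n},\qquad\norm{h_n(t)}\leq C\tau_n^{\sigma_0}e^{-cr_n},\qquad\tau_nU_nN_nM_n^{1/2}=1 .
\end{equation}
Moreover $\norm{v_0}_{D(A^s)}\leq C_s\tau_{n_*}^{\sigma_0-s}$ for $0\le s<\sigma_0$.

Perturbations of $h$ are measured by
\[
\norm\delta_{t,i}=\sum_{m\in\Z}\omega_t(m)\,\norm{\Lambda_t(\cdot,m)^i\,\hat\delta(\cdot,m)}_{\ell^2(\Z^2)},\qquad i=2,3,
\]
where
\[
\Lambda_t(k)=1+t^{1/2}(|\xi|^\alpha+|m|^\beta),\qquad\omega_t(0)=1,\qquad\omega_t(m)=\max\{1,(M/|m|)^{1/2}\}\quad(m\neq0).
\]
Note that $|\xi|\leq N\Lambda_t$, $|m|\leq M\Lambda_t$, $1\leq\omega_t\leq M^{1/2}$ and $\Lambda_t(k)\leq C\Lambda_t(k')+C\Lambda_t(k'')$. Let $\sigma=\sigma_0+\gamma$, and let $X$ be the Banach space of measurable functions on $(0,T)$ with values in the complexification of $L^2_{\bar\sigma}$ and finite norm
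\[
\norm\delta_X=\operatorname*{ess\,sup}_{0<t<T}t^{-\sigma}\norm{\delta(t)}_{t,3}.
\]
Finally, put $\cD F(t)=\int_0^te^{-(t-s)A}F(s)\,ds$.

\begin{lemma}\label{lem:basic}
The following estimates hold.
\begin{itemize}
\item[(a)] $\norm{\cD F}_X\leq C\sup_{t<T}t^{1-\sigma}\norm{F(t)}_{t,2}$.
\item[(b)] $\norm{\cF(\delta,\delta')}_{t,2}\leq Ct^{-1-\sigma_0}\norm\delta_{t,3}\norm{\delta'}_{t,3}$.
\item[(c)] $\norm{\cF(h(t),h(t))}_{t,2}\leq Ct^{\sigma_0-1+\frac1{8\beta}}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $s<t$ one has $\omega_t\leq\omega_s$ and $\Lambda_t^3e^{-(t-s)a}\leq C(t/(t-s))^{1/2}\Lambda_s^2$. The latter follows from \eqref{eq:symbol} by considering $s\leq t/2$ and $s>t/2$ separately. Now integrate in $s$, using $\sigma>0$.

(b) Let $\delta$ have frequency $k'$ and $\delta'$ frequency $k''$. The symbol of $\cF$ is bounded by $|\xi''|+|\xi'||m''|/|m'|$, where the second term is absent if $m'=0$. Its product with $\omega_t(m)$ is at most
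\[
CNM^{1/2}\,\omega_t(m')\omega_t(m'')\Lambda_t(k')\Lambda_t(k'').
\]
For the first term, and for the second if $|m'|\geq|m''|/2$, this follows from $\omega_t\leq M^{1/2}$. If $0<|m'|<|m''|/2$, use $\omega_t(m)\leq2\omega_t(m'')$ and $|m'|\omega_t(m')\geq M^{1/2}$. Young's inequality in $\xi$ and $\norm{\Lambda_t(\cdot,m)^{-2}}_{\ell^2}\leq CN$ contribute another factor $N$. It remains to note that $N^2M^{1/2}=t^{-1-\sigma_0}$.

(c) Let $F_n$ be the sum of the terms in $\cF(h,h)$ whose higher level is $n$. The interaction of $h_n$ with $h_{n'}$, $n'\leq n$, has symbol at most $C(N_n+N_{n'}M_n/M_{n'})$. The sequences
\[
U_n=\tau_n^{-1+\frac1{2\alpha}+\frac1{4\beta}}\qquad\text{and}\qquad U_nN_n/M_n=\tau_n^{-1+\frac3{4\beta}}
\]
grow geometrically. Estimating $\hat h_n$ in $\ell^2$ and $\hat h_{n'}$ in $\ell^1$, one gets from \eqref{eq:hn}
\begin{equation}\label{eq:Fn}
\sum_m\norm{\hat F_n(\cdot,m)}_{\ell^2}\leq C\tau_n^{\sigma_0}U_nN_ne^{-cr_n}=C\tau_n^{\sigma_0-1}M_n^{-1/2}e^{-cr_n}.
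\end{equation}
By (S), $F_n$ contains only the modes $m=0$, $m=\pm1$ and $|m|\geq\frac12M_n^{1/2}$.

For $m=\pm1$ the bound \eqref{eq:Fn} improves by a factor $M_n^{-1/2}$. Indeed, in divergence form the part $\partial_z(w(h_n)h_n)$ gains a factor $M_n^{-1}$, and the horizontal part is
\[
e_1\,\partial_x\big(B_{\kappa_n}B_{\kappa_n+1}+B_{\kappa_n'}B_{\kappa_n'-1}\big)\cos z .
\]
By the choice of signs, this vanishes if all four symbols $a(\cdot,\kappa)$ in \eqref{eq:h} are replaced by $a(\cdot,\kappa_n)$. The replacement causes an error $|e^{-ta(\xi,\kappa)}-e^{-ta(\xi,\kappa_n)}|\leq CM_n^{-1/2}e^{-cr_n}$, by \eqref{eq:symbol}.

On the support of $\hat F_n$ one has $\Lambda_t\leq C(1+r_n)$. As $M_n=Mr_n^{1/(2\beta)}$, it follows that
\[
\norm{F_n}_{t,2}\leq C\tau_n^{\sigma_0-1}M_n^{-1/2}\big(1+M^{1/2}M_n^{-1/4}\big)e^{-cr_n}\leq Ct^{\sigma_0-1}M^{-1/4}r_n^{3/8}e^{-cr_n},
\]
where $1-\sigma_0-\frac3{8\beta}\geq\frac38$ was used. Summation over $n$ proves (c).
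\end{proof}

The linearization at $h$ is the operator
\[
L\delta=-\cD\big(\cF(h,\delta)+\cF(\delta,h)\big).
\]
Let $P$ be the projection onto the modes $0<|m|\leq m_*$. The next lemma shows that $L$ essentially only couples these modes to the others.

\begin{lemma}\label{lem:L}
One has $\norm{\cF(h,\delta)+\cF(\delta,h)}_{t,2}\leq Ct^{-1}\norm\delta_{t,3}$. As operators on $X$,
\[
\norm L\leq C,\qquad PLP=0,\qquad\norm{(I-P)L(I-P)}\leq Cm_*^{-1/2},\qquad PL^2P=K+o(1),
\]
where $K\delta=2P\cD\,\partial_x\big((h\cdot e_1)\,\cD(w(P\delta)\partial_zh)\big)$.
\end{lemma}

\begin{proof}
Let $\delta$ have frequency $k'$ and $h_n$ frequency $k''$, and write $r=r_n$. The symbol of $\cF(h_n,\delta)+\cF(\delta,h_n)$ is at most
\[
|\xi'|+|\xi''|+|\xi''||m'|/|m''|+|\xi'||m''|/|m'| .
\]
The last term comes from $w(\delta)\partial_zh_n$ and is absent if $m'=0$. By \eqref{eq:hn},
\[
tU_nN=r^{1-\frac1{2\alpha}}M_n^{-1/2},\qquad tU_nN_nM/M_n=r^{1-\frac1{2\beta}}M_n^{-1/2}.
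\]
Also $\Lambda_t(k)\leq C(1+r)\Lambda_t(k')$. By Young's inequality, the mode $m'$ of $\delta$ therefore contributes to the mode $m$ of $t(\cF(h_n,\delta)+\cF(\delta,h_n))$, from the norm $\norm\cdot_{t,3}$ to the norm $\norm\cdot_{t,2}$, with a factor at most
\begin{equation}\label{eq:Gamma}
Cr^{1/2}e^{-cr}\,\Gamma,\qquad\Gamma=M_n^{-1/2}\Big(1+\frac{M_n}{|m'|}\Big)\frac{\omega_t(m)}{\omega_t(m')},
\end{equation}
again without $M_n/|m'|$ if $m'=0$. Recall that $M_n/2\leq|m''|\leq2M_n$. There are four cases.
\begin{itemize}
\item If $m'=0$, then $\omega_t(m)\leq C(1+r^{-1/4})$, so $\Gamma\leq C(1+r^{-1/4})M_n^{-1/2}$.
\item If $m=0$, then $\Gamma\leq CM_n^{-1/2}$.
\item If $0<|m'|\leq|m''|/2$, then $\omega_t(m)/\omega_t(m')\leq C(1+r)(|m'|/M_n)^{1/2}$, so $\Gamma\leq C(1+r)|m'|^{-1/2}$.
\item If $|m'|>|m''|/2$ and $m\neq0$, then $\omega_t(m)/\omega_t(m')\leq C(1+M_n/|m|)^{1/2}$, so $\Gamma\leq C(M_n^{-1/2}+|m|^{-1/2})$.
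\end{itemize}
Hence \eqref{eq:Gamma} is at most $Cr^{1/4}e^{-cr}$. It is at most $Cm_*^{-1/2}r^{1/4}e^{-cr}$ if neither $|m|$ nor $|m'|$ lies in $[1,m_*]$. Summing over $n$ and using Lemma~\ref{lem:basic} (a) gives the three bounds. Further, $PLP=0$ because $|m''|>2m_*$.

In $LP$, all terms except $w(P\delta)\partial_zh_n$ lack the factor $M_n/|m'|$, so their bounds improve by $m_*/M_n$. In $PL$, write the non-linearity in divergence form. There $|m'|$ and $|m''|$ are comparable to $M_n$. So the part $\partial_z(w(\delta)h_n+w(h_n)\delta)$ has symbol at most $C(|\xi'|+|\xi''|)m_*/M_n$, and its bound also improves by $m_*/M_n$. Since $\sum_{n\geq n_*}r_n^{1/4}e^{-cr_n}/M_n\to0$ as $t\to0$, all these terms are $o(1)$. Composing the remaining parts of $PL$ and $LP$ gives $K$.
\end{proof}

\subsection{A self-similar model for the linearized equation}\label{ss:model}
Let $a_0=a_\infty(\cdot,0)$ and $a_1=a_\infty(\cdot,1)$. For profiles $b,b'$, for $0<s<t$ and $\xi,\eta\in\R^2$, define the $2\times2$ matrix
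\begin{equation}\label{eq:G}
G[b,b'](t,s,\xi,\eta)=-\xi_1\,e_1\eta^T\int_s^t\!\!\int_{\R^2}b(p)b'(p')\,e^{-(t-t')a_0(\xi)-s(a_1(p)+a_1(p'))}\,\Phi(p)\,dp\,dt',
\end{equation}
where
\[
p'=\xi-\eta-p,\qquad\Phi(p)=e^{-(t'-s)(a_1(p)+a_1(\xi-p))} .
\]
Put $G=G[b_0,b_1]-G[b_1,b_0]$. Thus $G$ is obtained from $G[b_0,b_1]$ by replacing $\Phi(p)$ with $\Phi(p)-\Phi(p')$. The \emph{level $n$ rescaling} of a kernel $G$ is
\[
G_n(t,s,\xi,\eta)=\tau_n^{-1}N_n^{-2}\,G(t/\tau_n,s/\tau_n,\xi/N_n,\eta/N_n).
\]
For sequences $\phi=(\phi_j)_{j\geq1}$ in $L^2(\R^2;\C^2)$ set
\[
|\phi|_t=\sum_{j\geq1}j^{-1/2}\norm{W_t\phi_j}_{L^2},\qquad W_t(\xi)=(1+t^{1/2}|\xi|^\alpha)^3 .
\]
For $\theta>0$ and an interval $I$, let $Y_\theta(I)$ be the space with norm $\operatorname{ess\,sup}_{t\in I}t^{-\theta}|\phi(t)|_t$. The model operator is
\[
\cK\phi(t,\xi)=\cT\sum_{n\in\Z}\int_0^t\!\!\int_{\R^2}G_n(t,s,\xi,\eta)\phi(s,\eta)\,d\eta\,ds,\qquad(\cT\phi)_j=\frac{\phi_{j+1}}{j+1}-\frac{\phi_{j-1}}{j-1},
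\]
where the last fraction is omitted for $j=1$. Let $\Pi$ be the truncation to $j\leq m_*$. In the weighted $\ell^1$-norm above, $\cT$ is bounded and $\norm{\cT-\Pi\cT\Pi}\leq C/m_*$.

\begin{lemma}\label{lem:K}
For profiles supported in a fixed disc and all $\theta>0$,
\begin{equation}\label{eq:Knorm}
\norm\cK_{Y_\theta(0,\infty)\to Y_\theta(0,\infty)}\leq C_0\norm{b_0}_\infty\norm{b_1}_\infty\,\theta^{-3/2},
\end{equation}
where $C_0$ depends only on $A$ and the disc. Moreover, $\cK\colon Y_\theta(0,q)\to Y_\theta(1,q)$ is compact.
\end{lemma}

\begin{proof}
By bilinearity assume that the profiles are bounded by $1$. The kernels vanish unless $|\xi-\eta|\leq C$. Since $a_0\geq c|\xi|^{2\alpha}$ and $a_1\geq c\jb\xi^{2\alpha}$, the product of the exponentials in \eqref{eq:G} is at most $e^{-ct'-c(t-s)|\xi|^{2\alpha}}$. Also
\[
W_t(\xi)/W_s(\eta)\leq C(1+s)^{3/2}\big(1+(t-s)^{1/2}|\xi|^\alpha\big)^3,
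\]
which is absorbed by this exponential. With $d=\min\{1,t-s\}$, the $t'$-integral and the factor $\xi_1\eta^T$ contribute $Cd\jb\xi^2$. As $\alpha\geq1$, this is absorbed too, and
\begin{equation}\label{eq:G1}
W_t(\xi)\,|G[b,b']|\,W_s(\eta)^{-1}\leq C\,\mathbf 1_{|\xi-\eta|\leq C}\;e^{-cs-c(t-s)|\xi|^{2\alpha}} .
\end{equation}
For $G$ use in addition
\[
|\Phi(p)-\Phi(p')|\leq C(t'-s)\jb\xi^{2\alpha-1}e^{-c(t'-s)\jb\xi^{2\alpha}} .
\]
This turns $d\jb\xi^2$ into $d^2\jb\xi^{2\alpha+1}\leq d^{1/2}(d\jb\xi^{2\alpha})^{3/2}$. So $G$ satisfies \eqref{eq:G1} with an extra factor $d^{1/2}$. By Schur's test, the norm of $\cK$ is at most
\[
C\sup_{t>0}\int_0^t\Big(\frac st\Big)^\theta\sum_n\frac{e^{-cs/\tau_n}}{\tau_n}\Big(\frac{t-s}{\tau_n}\wedge1\Big)^{1/2}ds\leq C\int_0^1s^{\theta-1}\Big(\frac{1-s}s\wedge1\Big)^{1/2}ds\leq C\theta^{-3/2}.
\]

Schur's test also gives the following truncation property.
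\begin{itemize}
\item[(T)] If a kernel obeys \eqref{eq:G1}, then at time $t$ its level $n$ rescaling contributes at most $C_\theta\min\{r_n,r_n^{-\theta}\}$ to the operator norm in $Y_\theta$. Its part with $|\xi|\geq RN_n$ contributes at most $CR^{-2\alpha}$.
\end{itemize}
Hence $\cK\colon Y_\theta(0,q)\to Y_\theta(1,q)$ is a norm limit of operators involving finitely many $n$ and $j$ and only bounded $\xi$. These have continuous kernels on compact sets, and they are compact by the Arzel\`a-Ascoli theorem.
\end{proof}

To compare $L$ with $\cK$, take $\theta=\sigma+\frac1{4\beta}$ and $Y=Y_\theta(0,T)$. Write $P\delta=\sum_{j\leq m_*}\delta_j\cos jz$, and let $[\xi]$ be the lattice point nearest to $\xi\in\R^2$. Define $E\colon X\to Y$ by $(E\delta)_j(t,\xi)=\hat\delta_j(t,[\xi])$ for $j\leq m_*$ and $(E\delta)_j=0$ otherwise. Define $E'\colon Y\to X$ by taking the averages of $\phi_j$, $j\leq m_*$, over the unit cells as the coefficients $\hat\delta_j$. Then $E'E=P$. Since $M\geq m_*$ on $(0,T)$, one has $\omega_t(j)=t^{-1/(4\beta)}j^{-1/2}$ for $1\le j\leq m_*$, and therefore $\norm E+\norm{E'}\leq C$.

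\begin{lemma}\label{lem:approx}
On $Y$ one has $E\,PL^2P\,E'=\Pi\cK\Pi+o(1)$ and $\norm{\Pi\cK\Pi-\cK}\leq C/m_*$.
\end{lemma}

\begin{proof}
The second claim follows from the corresponding bound for $\cT$. For the first, it suffices by Lemma~\ref{lem:L} to consider $EKE'$. Let $\cD_m$ be the Duhamel operator with symbol $a(\cdot,m)$, acting on functions of $(t,x,y)$. Since $w(P\delta)=-\sum_jj^{-1}\div_H\delta_j\sin jz$, one finds
\begin{equation}\label{eq:Kexplicit}
K\delta=e_1P\sum_{j,\kappa,\tilde\kappa,\pm}\mp\frac\kappa{2j}\,\cD_{\kappa-\tilde\kappa\pm j}\,\partial_x\Big(B_{\tilde\kappa}\,\cD_{\kappa\pm j}\big(B_\kappa\div_H\delta_j\big)\Big)\cos(\kappa-\tilde\kappa\pm j)z .
\end{equation}
By (S), only $\kappa,\tilde\kappa$ from the same $\cC_n$ with $|\kappa-\tilde\kappa|\leq1$ contribute.

By \eqref{eq:hn} one has $M_n(\tau_nU_nN_n)^2=1$. Hence, in $EKE'$, the operator $M_n\cD_{\kappa-\tilde\kappa\pm j}\,\partial_x(B_{\tilde\kappa}\cD_{\kappa\pm j}(B_\kappa\div_H\cdot))e_1$ is the level $n$ rescaling of the kernel $G[b^{\tilde\kappa},b^\kappa]$ with two modifications:
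\begin{itemize}
\item the variables $\xi,\eta,p$ are rounded to $N_n^{-1}\Z^2$, so that the $p$-integral is a Riemann sum;
\item $a_0$ and $a_1$ are replaced by symbols $\tau_na(N_n\cdot,m)$, with $m$ bounded in the case of $a_0$ and $m/M_n\to1$ in the case of $a_1$.
\end{itemize}
By \eqref{eq:symbol}, these kernels obey \eqref{eq:G1} uniformly in $n$; they vanish where $\xi$ is rounded to $0$. By \eqref{eq:ainfty}, they converge to $G[b^{\tilde\kappa},b^\kappa]$ as $n\to\infty$, uniformly on bounded sets. Also $\kappa/M_n\to1$.

Now fix a large $R$. By (T), the levels with $r_n\notin[R^{-1},R]$, and the frequencies $|\xi|\geq RN_n$ of the other levels, contribute an amount which tends to zero as $R\to\infty$, uniformly in $T$. At each time $O(\log R)$ levels remain. They satisfy $\tau_n\leq RT$, so their indices tend to infinity as $T\to0$. Up to $o(1)$, the kernels may therefore be replaced by their limits, and the levels $n<n_*$ may be added.

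It remains to sum the limits. One has $\sum_\pm\mp\cos(\kappa-\tilde\kappa\pm j)z=2\sin((\kappa-\tilde\kappa)z)\sin jz$. So the terms with $\kappa=\tilde\kappa$ cancel. Each of the two pairs in (S), taken in both orders, contributes $j^{-1}G\sin z\sin jz$. The total is $j^{-1}G\,(\cos(j-1)z-\cos(j+1)z)$, which after applying $P$ is the kernel of $\Pi\cK\Pi$.
\end{proof}

\subsection{Instability of the model}\label{ss:unstable}
Call a bounded operator $Q$ on a Banach space \emph{$C$-unstable} if $I-Q$ has a non-trivial kernel and a linear right inverse of norm at most $C$. Two classical facts are used below, see \cite[Chapters 2 and 6]{Ransford}. Here $\spr$ denotes the spectral radius.
\begin{itemize}
\item (Vesentini) If $\cM(\mu)$ is an entire function with values in the bounded operators on a complex Banach space, then $\log\spr\cM(\mu)$ is subharmonic.
\item (Phragm\'en-Lindel\"of) If a subharmonic function on $\C$ is at most $C(1+|\mu|)^{2/3}$ everywhere and at most $c$ on $\R$, then it is at most $c$ everywhere.
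\end{itemize}

\begin{proposition}\label{prop:model}
There are hermitian profiles $b_0,b_1$ with the following property. For every $\theta\in(\sigma_0,1)$ outside a countable set there is $C_1$ such that $\cK$ is $C_1$-unstable on $Y_\theta(0,T)$ for all $T>0$.
\end{proposition}

\begin{proof}
All profiles in this proof are supported in the disc of radius $6$.

\emph{Step 1: the monodromy operator.} The dilation $S\phi(t,\xi)=\frac12\phi(qt,\xi/2)$ commutes with $\cK$, and $|S\phi(t)|_t=|\phi(qt)|_{qt}$. Let $\cK_0$ be the compression of $\cK$ to the time interval $(1,q)$. The norms of the spaces $Y_\theta(1,q)$ are all equivalent. So \eqref{eq:Knorm} with large $\theta$ shows that the Neumann series for $(I-\cK_0)^{-1}$ converges for all profiles. Hence every $\phi\in Y_{\sigma_0}(0,1)$ has a unique extension $\tilde\phi$ to $(0,q)$ with $\tilde\phi=\cK\tilde\phi$ on $(1,q)$. Define
\[
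\cM\phi=S\tilde\phi\in Y_{\sigma_0}(0,1).
\]
Extension by zero followed by $S$ has norm $q^{\sigma_0}$, and $\cM$ differs from this operator by a compact one, by Lemma~\ref{lem:K}. So the spectrum of $\cM$ in $|\zeta|>q^{\sigma_0}$ consists of isolated eigenvalues.

A number $\zeta$ with $|\zeta|=q^\theta>q^{\sigma_0}$ is an eigenvalue if and only if there is
\begin{equation}\label{eq:mode}
0\neq\phi\in Y_\theta(0,\infty)\quad\text{with}\quad S\phi=\zeta\phi,\quad\cK\phi=\phi .
\end{equation}
Indeed, an eigenvector can be extended to $(0,\infty)$ by $S\phi=\zeta\phi$. Then $\phi-\cK\phi$ obeys the same rule and vanishes on $(1,q)$, hence everywhere. The converse is clear. By \eqref{eq:mode} and \eqref{eq:Knorm},
\begin{equation}\label{eq:growth}
\log_q\spr\cM\leq\sigma_0+\big(C_0\norm{b_0}_\infty\norm{b_1}_\infty\big)^{2/3}.
\end{equation}

\emph{Step 2: complex profiles with $\spr\cM>q$.} On scalar sequences with norm $(\sum j^{-1}|\phi_j|^2)^{1/2}$, the operator $\cT$ is compact, skew-adjoint and non-zero. So it has an eigenvector $\mathbf e$ with eigenvalue $\vartheta\neq0$. The eigenvalue equation gives $\sum j^{-1/2}|\mathbf e_j|\leq C\sum j^{-3/2}|\mathbf e_j|<\infty$.

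Let $\chi_0,\chi_1\geq0$ be continuous, and positive exactly on $(-2,-1)^2$ and $(-4,-3)^2$, respectively. For $\Theta>0$ take
\[
b_0=-\Theta\vartheta^{-1}\chi_0,\qquad b_1=\chi_1 .
\]
Functions of the form $\phi_j=\mathbf e_j\,\varphi(t,\xi)\,e_1$ are invariant under $\cK$. On the scalar $\varphi$ it acts by the kernel $\Theta\sum_nG_n^+$, where
\[
G^+=\xi_1\eta_1\int_s^t\!\!\int_{\R^2}\chi_0(p)\chi_1(p')\,e^{-(t-t')a_0(\xi)-s(a_1(p)+a_1(p'))}\big(\Phi(p)-\Phi(p')\big)\,dp\,dt' .
\]
Let $\xi$ lie in the quadrant $(0,\infty)^2$. Then only $\eta\in\xi+(4,6)^2$ contribute, and these lie in the quadrant too. Moreover $|p|<|p'|$ and $|\xi-p|<|\xi-p'|$ on the support of the integrand. As $a_1$ is strictly increasing in the modulus of its argument, $\Phi(p)>\Phi(p')$ for $t'>s$. Thus $G^+>0$ for these $\xi,\eta$ and $s<t$. By the Neumann series, $\cM$ preserves the property that $\varphi\geq0$ on the quadrant.

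Let $O$ be the closed disc of radius $\frac12$ about $(10,10)$. For $t\in[1,2]$, $s\in[1/q,2/q]$, $\xi\in\frac12O$ and $\eta\in O$, one has $G^+\geq c>0$ by compactness. Keep only the level $n=0$ in $\tilde\phi=\cK\tilde\phi$. If $\varphi\geq0$ on the quadrant, it follows that $\cM$ multiplies the essential infimum of $\varphi$ over $[1/q,2/q]\times O$ by at least $c\Theta$, with $c>0$ independent of $\Theta$. Starting from the indicator function of this set gives $\spr\cM\geq c\Theta$. Fix $\Theta$ with $c\Theta>q$.

\emph{Step 3: hermitian profiles with $\spr\cM>q$.} Write the profiles of Step 2 as $b_j=b_j'+ib_j''$ with $b_j',b_j''$ hermitian. Let $\cM(\mu_0,\mu_1)$ be the monodromy operator for the profiles $b_j'+\mu_jb_j''$, $j=0,1$. It is entire in each variable. Hence $\log\spr\cM$ is subharmonic in each variable, and by \eqref{eq:growth} it is at most $C(1+|\mu_j|)^{2/3}$ when the other variable is fixed.

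Suppose that $\spr\cM\leq q$ on $\R^2$. The Phragm\'en-Lindel\"of principle extends this bound first to $\C\times\R$ and then to $\C^2$. At $(i,i)$ this contradicts Step 2. So $\spr\cM>q$ for some real $\mu_0,\mu_1$, and the corresponding profiles are hermitian. Fix them. By Step 1 there is a solution of \eqref{eq:mode} with $|\zeta|>q$. Its restriction is a non-zero element of the kernel of $I-\cK$ in $Y_\theta(0,T)$, for all $\theta\le1$ and $T>0$.

\emph{Step 4: the right inverse.} Let $\theta\in(\sigma_0,1)$ be such that $\cM$ has no eigenvalue of modulus $q^\theta$. This excludes at most countably many $\theta$. Identify $\phi\in Y_\theta(0,\infty)$ with the sequence $\phi^i=(S^i\phi)|_{(1,q)}$, $i\in\Z$, normed by $\sup_iq^{-i\theta}\norm{\phi^i}$. Then
\[
(\cK\phi)^i=\sum_{j\geq0}\cK_j\phi^{i-j},
\]
where by Lemma~\ref{lem:K} the $\cK_j$ are compact and $\norm{\cK_j}\leq Cq^{j\sigma_0}$. The symbol $I-\sum_j\zeta^{-j}\cK_j$ is holomorphic for $|\zeta|>q^{\sigma_0}$, and non-zero elements of its kernel give solutions of \eqref{eq:mode}. By the Fredholm alternative, it is invertible on the circle $|\zeta|=q^\theta$, and hence on an annulus around it. The Laurent expansion $\sum_{j\in\Z}\zeta^{-j}R_j$ of the inverse satisfies $\sum_jq^{-j\theta}\norm{R_j}<\infty$. Convolution with $(R_j)$ therefore inverts $I-\cK$ on $Y_\theta(0,\infty)$.

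Finally, $\cK\phi(t)$ depends only on the values of $\phi$ before $t$. So extending by zero, inverting and restricting gives a right inverse on $Y_\theta(0,T)$, with norm bounded independently of $T$.
\end{proof}

\subsection{Non-uniqueness}
The instability is transferred from $\cK$ to $L$ by the following elementary observations.

\begin{lemma}\label{lem:abstract}\leavevmode
\begin{itemize}
\item[(a)] If $Q$ is $C$-unstable and $\norm{Q'-Q}\leq1/(4C)$, then $Q'$ is $2C$-unstable.
\item[(b)] Let $Q_1,Q_2$ be bounded operators acting in opposite directions between two Banach spaces. If $Q_1Q_2$ is $C$-unstable, then $Q_2Q_1$ is $(1+C\norm{Q_1}\norm{Q_2})$-unstable.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R$ be the given right inverse and $\phi\neq0$ an element of the kernel. In (a), $R'=R(I-(Q'-Q)R)^{-1}$ is a right inverse of $I-Q'$, and $\phi+R'(Q'-Q)\phi\neq0$ lies in its kernel. In (b), take $I+Q_2RQ_1$ and $Q_2\phi$.
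\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PE} (b)]
Fix the profiles from Proposition~\ref{prop:model}. For $\gamma\in(0,\frac1{8\beta})$, the number $\theta=\sigma_0+\gamma+\frac1{4\beta}$ lies in $(\sigma_0,1)$. Fix $\gamma$ such that $\theta$ is not exceptional.

For $m_*$ large, any admissible $n_*$, and $T$ small depending on both, Lemmas~\ref{lem:approx} and~\ref{lem:abstract} (a) show that $E\,PL^2P\,E'$ is $2C_1$-unstable. By Lemma~\ref{lem:abstract} (b) and $E'E=P$, the operator $PL^2P$ is $C_2$-unstable on $X$. Since $PLP=0$, one has $(PL)^2=(LP)^2=0$ and
\[
I-PL-LP=(I-PL)(I-PL^2P)(I-LP).
\]
The outer factors have the inverses $I+PL$ and $I+LP$. So $PL+LP$ is $C_3$-unstable, where $C_2$ and $C_3$ do not depend on $m_*,n_*,T$. By Lemma~\ref{lem:L},
\[
\norm{L-PL-LP}=\norm{(I-P)L(I-P)}\leq Cm_*^{-1/2}.
\]
Fix $m_*$ so large that this is at most $1/(4C_3)$. Then fix $n_*$, as large as is needed to make $v_0$ small. For all sufficiently small $T$, the operator $L$ is now $2C_3$-unstable on $X$. As $h$ is real, taking real and imaginary parts gives a real $\delta_*$ with $L\delta_*=\delta_*$ and $\norm{\delta_*}_X=1$, and a right inverse $R$ of $I-L$ on the real subspace of $X$, with norm bounded independently of $T$.

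For $\rho\in[-1,1]$ consider the fixed point problem
\begin{equation}\label{eq:fix}
\delta=\rho\,\delta_*-R\,\cD\big(\cF(\delta,\delta)+\cF(h,h)\big).
\end{equation}
Lemma~\ref{lem:basic} gives
\[
\norm{\cD\cF(\delta,\delta')}_X\leq CT^\gamma\norm\delta_X\norm{\delta'}_X,\qquad\norm{\cD\cF(h,h)}_X\leq CT^{\frac1{8\beta}-\gamma}.
\]
So for a sufficiently small $T=T_0$, the right-hand side of \eqref{eq:fix} is a contraction on the ball of radius $2$. Let $\delta^\rho$ be its fixed point. Equation \eqref{eq:fix} determines $\rho$ from $\delta^\rho$, so these functions are pairwise different. Applying $I-L$ to \eqref{eq:fix} shows that $v^\rho=h+\delta^\rho$ satisfies
\[
v^\rho(t)=e^{-tA}v_0-\cD\cF(v^\rho,v^\rho)(t).
\]

By Lemmas~\ref{lem:basic} and~\ref{lem:L}, $\norm{\cF(v^\rho,v^\rho)(t)}\leq Ct^{\sigma_0-1}$. Thus $v^\rho$ solves a linear equation $\partial_tv+Av=F$ with $F\in L^1(0,T_0;L^2)$. It therefore belongs to $C([0,T_0];L^2_{\bar\sigma})\cap L^2(0,T_0;\cV)$, attains the value $v_0$, and satisfies the energy identity of that equation. For $t>0$, the function $h(t)$ is smooth and $\norm{\delta^\rho(t)}_{t,3}<\infty$. Hence $v^\rho(t)\in D(A)$, and the Fourier series of $\nabla v^\rho(t)$ and $w(v^\rho(t))$ converge absolutely. Integration by parts gives $\jb{\cF(v^\rho,v^\rho),v^\rho}=0$, which proves the energy equality on $[0,T_0]$.

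Finally, continue each $v^\rho$ beyond $T_0$ by a Leray-Hopf solution with initial value $v^\rho(T_0)$. The assertions about $v_0$ were noted after \eqref{eq:hn}.
\end{proof}

\end{document}
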